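# Sharp stability of the Minimal Entropy of 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pieroni proved that the cube of the Minimal Entropy of a closed orientable 3-manifold is eight times the volume of its hyperbolic pieces. We extend this formula to all closed 3-manifolds and describe the metrics which almost attain it. With no curvature assumption, a metric within $\delta$ of the infimum lies, at every fixed scale, within Gromov–Prokhorov distance $O(\delta^{1/3})$ of the union of the hyperbolic pieces. The exponent is optimal for every 3-manifold having such a piece. In dimension $n\ge3$ the optimal exponent is $2/(n+3)$. For closed hyperbolic manifolds this answers a question of Song.

**Notation.** Manifolds and metrics are smooth, $n\ge3$ and $h=n-1$. We write $\mathbb H$ for hyperbolic $n$-space, $\overline{\mathbb H}$ for its compactification and $|pq|$ for its distance. The positive constants $C,c$ may change from line to line, but never depend on the metric $g$ or on the parameters $\delta,r,\varepsilon$.

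## 1. Introduction

The *volume entropy* $\operatorname{Ent}(Y,g)$ of a closed Riemannian $n$-manifold is the exponential growth rate of the volume of balls in its universal cover. The *Minimal Entropy* of $Y$ is
$$\operatorname{MinEnt}(Y)=\inf_g\ \operatorname{Ent}(Y,g)\operatorname{Vol}(Y,g)^{1/n}.$$
Katok [Ka] computed it for surfaces. Besson, Courtois and Gallot [BCG] showed that on a closed hyperbolic manifold of dimension at least 3 the infimum is attained exactly at the metrics of constant curvature. Developing ideas of Souto [Sou], Pieroni [Pi] proved that
$$\operatorname{MinEnt}(Y)^3=8\operatorname{Vol}(X)$$
for every closed orientable 3-manifold $Y$, where $X$ is the disjoint union of its hyperbolic pieces.

This formula does not describe the metrics which approach the infimum. The closest result in that direction is due to Song [So1]. On a closed oriented hyperbolic manifold of dimension at least 3, he proved that normalized minimizing sequences converge to the hyperbolic metric after sets of small volume and small boundary area have been removed. Distances are then measured along paths avoiding those sets, and the proof, by compactness, gives no rate. Song asked whether the manifolds themselves converge in the Gromov–Prokhorov topology. In [So2] he outlined a uniqueness theorem for the related spherical Plateau problem on closed oriented 3-manifolds, and Jang [Ja] studied stability for products of rank one spaces.

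We obtain the optimal rate, for all closed 3-manifolds. Call a metric $g$ on $Y$ *$\delta$-minimal* if
$$\operatorname{Ent}(Y,g)\le n-1,\qquad \operatorname{Vol}(Y,g)\le\operatorname{Vol}(X)+\delta .$$
Distinct components of $X$ are at infinite distance, so we compare distances up to an arbitrary scale $R>0$. Let $\square_R(g,X)$ be the infimum of the $\epsilon>0$ for which there is a measure on $Y\times X$ such that:

- its marginals are at most the volume measures;
- its mass is at least $\max\{\operatorname{Vol}(Y,g),\operatorname{Vol}(X)\}-\epsilon$;
- any $(x,p),(y,q)$ in its support satisfy $|\min\{d_Y(x,y),R\}-\min\{d_X(p,q),R\}|\le\epsilon$.

Up to normalization this is Gromov's box distance between the truncated metric measure spaces [Gr2, Chapter $3\frac12$]. It is equivalent to their Gromov–Prokhorov distance [Lö], and it vanishes only when they are isomorphic.

**Theorem 1.1.** *Let $Y$ be a closed connected 3-manifold, orientable or not, and let $X$ be the union of its hyperbolic pieces (see §2.2). Then $\operatorname{MinEnt}(Y)^3=8\operatorname{Vol}(X)$. If $X\neq\emptyset$, then for every $R>0$ there are $C,c>0$ such that:*

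*a) the infimum is attained only if $Y$ is hyperbolic, and only at metrics of constant curvature;*

*b) for $0<\delta\le1$, every $\delta$-minimal metric satisfies $\square_R(g,X)\le C\delta^{1/3}$;*

*c) for every sufficiently small $\delta>0$, some $\delta$-minimal metric satisfies $\square_R(g,X)\ge c\,\delta^{1/3}$.*

We deduce this from a statement valid in every dimension. Hyperbolic parts and full hyperbolic parts are defined in §2.1.

**Theorem 1.2.** *Let $X$ be a hyperbolic part of a closed connected $n$-manifold $Y$, $n\ge3$, and let $R>0$.*

*a) Every metric satisfies $\operatorname{Ent}(Y,g)^n\operatorname{Vol}(Y,g)\ge(n-1)^n\operatorname{Vol}(X)$. If $X\ne\emptyset$, equality forces constant negative curvature. If $X$ is full, then $\operatorname{MinEnt}(Y)^n=(n-1)^n\operatorname{Vol}(X)$.*

*b) If $X\neq\emptyset$ and $0<\delta\le1$, every $\delta$-minimal metric satisfies $\square_R(g,X)\le C\delta^{2/(n+3)}$.*

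*c) If $X$ is full and non-empty, then for every sufficiently small $\delta>0$ some $\delta$-minimal metric satisfies $\square_R(g,X)\ge c\,\delta^{2/(n+3)}$.*

*The constants depend only on $Y$, its hyperbolic part and $R$.*

A closed hyperbolic manifold is a full hyperbolic part of itself. Taking $R$ larger than its diameter answers Song's question.

**Corollary 1.3.** *Let $(Y,g_0)$ be a closed hyperbolic $n$-manifold, $n\ge3$. If $\operatorname{Vol}(Y,g_i)=\operatorname{Vol}(Y,g_0)$ and $\operatorname{Ent}(Y,g_i)\to n-1$, then $(Y,g_i)\to(Y,g_0)$ in the Gromov–Prokhorov topology.*

Our main tool is the barycentre method of [BCG]. In place of the non-positively curved targets of [Pi], we retract the universal cover onto each hyperbolic piece, in the spirit of Gromov's additivity theorem for the simplicial volume [Gr1]. The control of the barycentre map near points of almost maximal Jacobian follows [BBCG]. Lifting curves by the coarea formula is an idea of [So1], and Lemma 5.2(i) adapts Sullivan's shadow lemma [Su]. The new step is to compare the distance functions of $g$ directly with hyperbolic Busemann functions, averaging over a shadow of carefully chosen size. The upper bound for MinEnt is close to the collapsing constructions of [BS]. Our extremal examples contain a thin shortcut. Such shortcuts are known to raise the entropy [So1, KSX], and we bound this increase from above.

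Section 2 contains the topological input, and Sections 3 and 4 bound MinEnt from above and below. Section 5 proves the stability estimate, and Section 6 shows that it is sharp.

## 2. Hyperbolic parts of closed manifolds

### 2.1. Definitions

Let $X$ be a finite, possibly empty, disjoint union of finite volume hyperbolic orbifolds $X_j=\Gamma_j\backslash\mathbb H$, non-singular outside a given finite set $P\subset X$. Remove disjoint horospherical neighbourhoods of the cusps and small round balls centred at the points of $P$. What remains is a compact manifold $\bar X=\bigsqcup\bar X_j$, the *core*. Stretching its collars radially identifies its interior with $X\smallsetminus P$. Since $n\geq3$, we have $\pi_1(\bar X_j)=\Gamma_j$.

**Definition 2.1.** We say that $X$ is a *hyperbolic part* of $Y$ if $\bar X$ is embedded in $Y$ with $\pi_1$-injective components. Let $X_j^+$ be disjoint closed collar neighbourhoods of the $\bar X_j$. The hyperbolic part is *full* if $Y$ has a finite open cover of multiplicity at most $n$ such that:

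- for each $j$, one member lies between $\bar X_j$ and $X_j^+$;
- the other members are disjoint from $\bar X$, and the fundamental groups of their components have virtually nilpotent image in $\pi_1(Y)$.

### 2.2. The case of 3-manifolds

We use geometrization in the following form.

**Geometrization Theorem.** *A closed 3-manifold can be cut along finitely many disjoint, two-sided, $\pi_1$-injective spheres, projective planes, tori and Klein bottles so that each piece*

1. *is a core as in §2.1, or*
2. *has virtually nilpotent fundamental group, or*
3. *comes from a compact Seifert manifold, or from its quotient by a fibre-preserving involution with isolated fixed points, by removing small balls about finitely many points, including the singular ones.*

For orientable manifolds this is Perelman's theorem, see [BBBMP]. Otherwise one works equivariantly on the orientable double cover. The splitting spheres can be chosen invariant [MY], and the covering involution extends linearly over the capping balls. The splitting tori and the Seifert fibrations over hyperbolic bases can be chosen invariant [MS], as can the hyperbolic structures [DL]. One cuts along the boundary of an invariant product neighbourhood of these surfaces and passes to the quotient.

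The space $X$ in Theorem 1.1 is the union of the complete orbifolds coming from the pieces of type 1. It is a manifold when $Y$ is orientable.

**Proposition 2.2.** *This $X$ is a full hyperbolic part of $Y$. Hence Theorem 1.2 implies Theorem 1.1.*

*Proof.* The pieces are $\pi_1$-injective because the cutting surfaces are. We map $Y$ to a 2-dimensional polyhedron as follows. Thicken each cutting surface to a product and map it to an interval. Collapse each piece of type 1 or 2 to a point. Project each piece of type 3 to its base, and collapse there each component of the image of its boundary.

Every fibre of this map other than the $\bar X_j$ has a neighbourhood with virtually nilpotent fundamental group. Take a fine triangulation having the images of the $\bar X_j$ among its vertices. The preimages of the open stars of the vertices form the required cover. ∎

## 3. Bounding MinEnt from above

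For later use, we allow the hyperbolic metric to be modified on a compact set.

**Proposition 3.1.** *Let $X$ be a full hyperbolic part of $Y$. Let $g'$ be a metric on $X$ which is the hyperbolic one outside a compact subset of $X\smallsetminus P$, and let $d'$ be its lifted distance. Suppose that $s>0$ and that $\sum_{\gamma\in\Gamma_j}e^{-s\,d'(o,\gamma o)}<\infty$ for each $j$, where $o\in\mathbb H$. Then there are metrics $g_\varepsilon$ on $Y$ with*
$$\limsup_{\varepsilon\to0}\operatorname{Ent}(Y,g_\varepsilon)\le s,\qquad\lim_{\varepsilon\to0}\operatorname{Vol}(Y,g_\varepsilon)=\operatorname{Vol}(X,g').$$
*For small $\varepsilon$, $(Y,g_\varepsilon)$ contains a Riemannian copy of any given compact subset of $(X\smallsetminus P,g')$.*

*Proof.* Fix a metric $g_1$ on $Y$. By radial stretching, identify $\bar X_j$ with the complement in $X_j$ of the cusps beyond depth $\log(1/\varepsilon)$ and of the $2\varepsilon$-balls about $P$. Identify $X_j^+\smallsetminus\bar X_j$ with the next layer of thickness $\varepsilon$. On this layer $g'$ is uniformly comparable to $\varepsilon^2g_1$. So $g'|_{\bar X}$ extends to a metric $g'_\varepsilon$ on $Y$ which dominates $g'$ on each $X_j^+$ and is uniformly comparable to $\varepsilon^2g_1$ off $\bar X$.

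Let $(\psi_i)$ be a partition of unity subordinate to the cover in Definition 2.1, and put
$$\lambda=\log^2(1/\varepsilon),\qquad g_\varepsilon=g'_\varepsilon+(2n\lambda)^2\sum_i d\psi_i^2 .$$
The added form vanishes on $\bar X$ and has rank at most $n-1$ everywhere. Therefore $\operatorname{Vol}(Y\smallsetminus\bar X,g_\varepsilon)\le C\varepsilon\lambda^{n-1}\to0$.

Fix a compact set $\mathcal D\subset\widetilde Y$ whose translates cover $\widetilde Y$. If $B$ translates of $\mathcal D$ lie within $g_\varepsilon$-distance $\lambda$ of $\mathcal D$, then subdividing paths gives $\operatorname{Ent}(Y,g_\varepsilon)\le\lambda^{-1}\log B$.

A path of length at most $\lambda$ stays in the support of a single $\psi_i$, because some $\psi_i$ is at least $1/n$ at its origin. If this support lies in $X_j^+$, the hypothesis on $s$ shows that such paths reach at most $Ce^{s(\lambda+C\log(1/\varepsilon))}$ translates. Otherwise the path has $g_1$-length at most $C\lambda/\varepsilon$, and it lies in a fixed compact submanifold whose components have groups of polynomial growth as images in $\pi_1(Y)$. Such paths reach at most $C(\lambda/\varepsilon)^C$ translates. Thus $\lambda^{-1}\log B\le s+o(1)$. ∎

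Taking $g'$ hyperbolic and $s\downarrow h$, we get $\operatorname{MinEnt}(Y)^n\le h^n\operatorname{Vol}(X)$ whenever $X$ is full.

## 4. The lower bound via the barycentre method

In Sections 4 and 5, $X$ is a non-empty hyperbolic part of $Y$. Until §5.5 we assume $\operatorname{Ent}(Y,g)<h$.

### 4.1. The natural maps

Let $d$ be the distance of $\widetilde Y$, and choose $\lambda<1$ with $\lambda h>\operatorname{Ent}(Y,g)$. Average $\lambda\,d(\exp_xv,z)$ over short vectors $v$ with a smooth radial kernel. This gives a diagonally $\pi_1(Y)$-invariant function $b_z(x)$ with $|b_z-\lambda d(\cdot,z)|\le1$ and $|\nabla b_z|\le1$, whose $x$-derivatives of each positive order are bounded. Define probability measures on $\widetilde Y$ by
$$d\mu_x(z)=Z(x)^{-1}e^{-hb_z(x)}\,dz .$$
They satisfy
$$\mu_x\le e^{2h\,d(x,y)}\mu_y.\tag{4.1}$$

Let $W$ be a component of the preimage of $\operatorname{int}\bar X_j$ in $\widetilde Y$, with stabilizer $\Gamma\cong\Gamma_j$. It is identified with $\mathbb H\smallsetminus\widetilde P$, where $\widetilde P$ is the preimage of $P\cap X_j$. Since $\widetilde Y$ is simply connected, each component of $\partial W$ separates it. So each component of $\widetilde Y\smallsetminus W$ contains exactly one component of $\partial W$. Sending it to the corresponding cusp point or point of $\widetilde P$ extends the identification to a continuous $\Gamma$-equivariant map
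$$\pi:\widetilde Y\to\overline{\mathbb H}.$$
We make these choices equivariantly in $W$.

For $w\in\overline{\mathbb H}$ let $\beta_w(p)$ be a Busemann function if $w\in\partial\mathbb H$, the distance $|pw|$ if $w\in\widetilde P$, and $\log\cosh|pw|$ otherwise. These functions are convex, and strictly so in the last case. Put $\eta_w=-\nabla\beta_w$. On $\mathbb H\smallsetminus\widetilde P$ we have $|\eta_w|\le1$, with equality exactly in the first two cases, and
$$\operatorname{Hess}\beta_w\ge I-\eta_w\otimes\eta_w,\qquad\operatorname{Tr}\operatorname{Hess}\beta_w(p)\ge h+e^{-2|pw|}.\tag{4.2}$$
Let $\theta_w(p)$ be the vector at $p$ of length $\tanh|pw|$ pointing to $w$. It is the coordinate of $w$ in the Klein model centred at $p$, and it equals $\eta_w(p)$ unless $w\in\widetilde P$. Set
$$\mathcal V(x,p)=\int\eta_{\pi(z)}(p)\,d\mu_x(z),\qquad U_W=\{x:\mathcal V(x,p)=0\text{ for some }p\in\mathbb H\smallsetminus\widetilde P\}.$$

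**Lemma 4.1.**

*(i) The set $U_W$ is open. For $x\in U_W$ the zero $p=F(x)$ is unique and depends smoothly on $x$.*

*(ii) If $x\in U_W$ and $W'\ne W$, the component of $\widetilde Y\smallsetminus W'$ containing $W$ has $\mu_x$-mass greater than $1/2$. The sets $U_W$ are pairwise disjoint.*

*(iii) The map $F:U_W\to\mathbb H\smallsetminus\widetilde P$ is proper and onto.*

*Proof.* (i) The field $-\mathcal V(x,\cdot)$ is the gradient of a convex function on $\mathbb H$. Its Hessian is positive definite off $\widetilde P$, because $\mu_x(W)>0$. Apply the implicit function theorem.

(ii) On a component of $\widetilde Y\smallsetminus W$ the integrand of $\mathcal V$ is a constant unit vector, while on $W$ it has norm less than 1. Hence, for $x\in U_W$, every such component has mass less than $1/2$. The complement of the component containing $W'$ is connected, contains $W$ and misses $W'$. This gives the first assertion, which in turn excludes $x\in U_{W'}$.

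(iii) Choose $R_0$, depending on $g$, with $\mu_x(B(x,R_0))\ge9/10$ for all $x$. Let $\mathcal K\subset\mathbb H\smallsetminus\widetilde P$ be compact. We claim that, for $x$ outside some compact set and $p\in\mathcal K$, there is a unit vector $e$ at $p$ with
$$\langle\eta_{\pi(z)}(p),e\rangle\ge1/2\quad\text{for all }z\in B(x,R_0).$$
This is clear if the ball misses $W$. Otherwise the ball lies in $\gamma B_0$, where $B_0$ is a fixed compact set and $\gamma\in\Gamma$ tends to infinity with $x$. The set $\pi(B_0)$ lies in the closure of a bounded neighbourhood of a point together with finitely many rays from it to cusp points. These rays project properly to $X$, so the distance from $\mathcal K$ to their $\gamma$-translates tends to infinity. Thus $\gamma\pi(B_0)$ is far from $p$ and has small visual diameter, which proves the claim.

It follows that $(1-\tau)\mathcal V(x,p)+\tau\theta_{\pi(x)}(p)$ has positive product with $e$ for all $\tau\in[0,1]$. At $\tau=0$ this gives properness. At $\tau=1$, for fixed $p$, this function of $x$ has a single zero, which is non-degenerate. By homotopy invariance of the degree mod 2, it also has a zero at $\tau=0$. ∎

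By equivariance, we obtain an open set $U\subset Y$ and a surjective map $F:U\to X\smallsetminus P$. We use the same letters for objects on $U$ and their lifts to $U_W$.

### 4.2. The Jacobian estimate

We need the following inequality from [BCG, Appendix B5].

**Lemma 4.2 (Algebraic).** *For $n\ge3$ there is $a_n>0$ such that every positive definite symmetric $n\times n$ matrix $H$ of trace 1 satisfies*
$$\varphi(H):=\frac{h^n}{n^{n/2}}\,\frac{(\det H)^{1/2}}{\det(I-H)}\le1-a_n|H-I/n|^2 .$$

If $H>0$ and $\operatorname{Tr}H\le1$, put $H_1=H+\frac{1-\operatorname{Tr}H}{n}I$. Looking at the least eigenvalue gives $\det H\le\operatorname{Tr}H\cdot\det H_1$. Hence
$$\varphi(H)\le(\operatorname{Tr}H)^{1/2}\big(1-a_n|H_1-I/n|^2\big).\tag{4.3}$$

At a point $x\in U_W$ write $\xi_z=-\nabla b_z(x)$, $\eta_z=\eta_{\pi(z)}(F(x))$ and $J=|\det dF|$. Integrating against $\mu_x$, define
$$H=\int\eta_z\otimes\eta_z,\qquad H'=\int\xi_z\otimes\xi_z,\qquad M=\int\eta_z\otimes\xi_z,\qquad K=\int\operatorname{Hess}\beta_{\pi(z)}.$$
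Differentiating $\mathcal V(x,F(x))=0$ and using (4.2), we get
$$K\,dF=hM,\qquad K\ge I-H.\tag{4.4}$$

**Lemma 4.3.** *We have $J\le1$. There is $\varepsilon_0=\varepsilon_0(n)>0$ such that, if $k^2:=1-J\le\varepsilon_0$ at $x$, then some linear isometry $O:T_x\widetilde Y\to T_{F(x)}\mathbb H$ satisfies*
$$|dF-O|+|H-I/n|\le Ck,$$
$$\int\big(1-\langle O\xi_z,\eta_z\rangle\big)\,d\mu_x+\int e^{-2|F(x)\,\pi(z)|}\,d\mu_x\le Ck^2.$$

*Proof.* Suppose $J>0$. Then $H$ and $H'$ are positive definite, of trace at most 1. By Cauchy–Schwarz, $M=H^{1/2}QH'^{1/2}$ with $Q$ of operator norm at most 1. So
$$J=\frac{\det(I-H)}{\det K}\cdot|\det Q|\cdot\det(nH')^{1/2}\cdot\varphi(H).$$
Each factor is at most 1, and therefore at least $J=1-k^2$.

By (4.3) and the quantitative arithmetic–geometric mean inequality, $H$ and $H'$ equal $I/n+O(k)$ and have traces $1-O(k^2)$. The first two factors give $K=I-H+O(k^2)$ and $|Q-O|\le Ck^2$ for an isometry $O$. Now (4.4) yields $|dF-O|\le Ck$. Moreover, in the Hilbert–Schmidt norm,
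$$2\int\langle O\xi_z,\eta_z\rangle\,d\mu_x=\operatorname{Tr}H+\operatorname{Tr}H'-|H^{1/2}-OH'^{1/2}O^{-1}|^2+O(k^2)=2-O(k^2).$$
Finally $\operatorname{Tr}K=h+O(k^2)$, and (4.2) gives the last estimate. ∎

Let $N(p)\ge1$ be the number of preimages of $p\in X\smallsetminus P$. By the area formula,
$$\operatorname{Vol}(Y,g)-\operatorname{Vol}(X)=\operatorname{Vol}(Y\smallsetminus U)+\int_U(1-J)+\int_X(N-1)\ \ge0.\tag{4.5}$$
By scaling, this proves the inequality of Theorem 1.2 a).

### 4.3. Almost minimal metrics

Assume now that $g$ is $\delta$-minimal. Decrease $\varepsilon_0$ so that $J\ge1-\varepsilon_0$ implies $\operatorname{Tr}H^2<2/5$ and $|dF(v)|\ge|v|/2$. Put
$$G=\{x\in U:\ J(x)\ge1-\varepsilon_0,\ N(F(x))=1\}.$$
On $G$ define $k=(1-J)^{1/2}$ and $E(x,z)=1-\langle O\xi_z,\eta_z\rangle\geq 0$. Off $G$ put $k=E=1$. Since $N\le2(N-1)$ where $N>1$, identity (4.5) gives
$$\int_Yk^2\le C\delta .\tag{4.6}$$

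**Lemma 4.4.** *There is a domain $\Omega\supset G$, closed in $U$ and with smooth relative boundary $\Sigma$, such that $|dF|\le C$ on $\Omega$ and $\operatorname{Area}(\Sigma)\le C\delta$.*

*Proof.* Where $\operatorname{Tr}H^2\le1/2$, (4.4) gives $|dF|\le C$. The Hessians of the $\beta_w$ at $F(x)$ are uniformly bounded, except possibly for one nearby point $w\in\widetilde P$. The contribution of that point to $K\,dF=hM$ is bounded too, by subtraction. Thus $\int|\operatorname{Hess}\beta_{\pi(z)}\circ dF|\,d\mu_x\le C$.

Together with (4.1), this gives $|\nabla\operatorname{Tr}H^2|\le C$ on that region. By (4.6) and the coarea formula, we can take $\Omega=\{\operatorname{Tr}H^2\le a\}$ for a suitable regular value $a\in(2/5,1/2)$. ∎

For vectors in the unit ball,
$$2(1-\langle v,w\rangle)=|v-w|^2+(1-|v|^2)+(1-|w|^2).\tag{4.7}$$
In particular, $1-\langle v,w\rangle$ satisfies the triangle inequality up to a factor 2, and $|O\xi_z-\eta_z|^2\le2E$ on $G$.

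The functions
$$u_z=b_z-\beta_{\pi(z)}\circ F$$
measure the difference between the two geometries. We have $\nabla u_z=dF^*\eta_z-\xi_z$, $\nabla\log Z=h\int\xi_z\,d\mu_x$ and $\int\eta_z\,d\mu_x=0$. Therefore, on $\Omega$,
$$\int E(x,z)\,d\mu_x(z)\le Ck^2,\qquad|\nabla u_z|\le C(E^{1/2}+k),\qquad|\nabla\log Z|\le Ck.\tag{4.8}$$

## 5. Bounding the Gromov–Prokhorov distance from above

Define $r$ and $T$ by
$$\delta=r^{n+3},\qquad T=\log(1/r),$$
and assume that $r$ is small. We shall show that, off a set of volume $O(r^2)$, the map $F$ distorts truncated distances by $O(r^2)$.

### 5.1. Lifting paths

Let $\sigma$ be a path in $\mathbb H\smallsetminus\widetilde P$ made of finitely many smooth embedded arcs $\sigma_i$. Call it *generic* if the arcs are transverse to $F$ and their endpoints are regular values. By Sard's theorem, all the random paths used below are almost surely generic. Put
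$$\Delta(\sigma_i)=\int_{\Omega\cap F^{-1}\sigma_i}k^2\,ds+\#(\Sigma\cap F^{-1}\sigma_i),\qquad\Delta(\sigma)=\sum_i\Delta(\sigma_i).$$

**Lemma 5.1.** *Let $\sigma$ be a generic path starting at $F(x)$, with $x\in G$ and $\Delta(\sigma)<1$. There is a unit speed path $\hat\sigma$ in $\Omega$ from $x$ to a preimage of the endpoint of $\sigma$, such that $F\circ\hat\sigma$ moves along $\sigma$, and moves forwards whenever $\hat\sigma\in G$. The part $\hat\sigma_i$ lying over $\sigma_i$ runs through each point at most once, and*
$$\operatorname{len}\hat\sigma_i\le2\operatorname{len}\sigma_i+\Delta(\sigma_i),\qquad\operatorname{len}\hat\sigma_i\le\operatorname{len}\sigma_i+C\int_{\hat\sigma_i}k,\qquad\Big(\int_{\hat\sigma_i}k\Big)^2\le\Delta(\sigma_i)\operatorname{len}\hat\sigma_i .$$

*Proof.* The set $\{(s,y):y\in\Omega,\ F(y)=\sigma(s)\}$ is compact by properness, and it avoids $\Sigma$. It is therefore a 1-manifold with boundary over the ends of $\sigma$. Exactly one boundary point lies over the initial end, so its component is an arc reaching the other end. Let $\hat\sigma$ be the projection of this arc to $\Omega$.

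A parameter $s$ at which the arc lies in $G$ is taken only once, so it is crossed forwards. The length bounds follow from $|dF(v)|\ge\max\{1/2,1-Ck\}|v|$ on $G$ and from $k=1$ off $G$. The last inequality is Cauchy–Schwarz. ∎

### 5.2. The good set

Let $m$ be the image under $F$ of the measure $k^2\operatorname{vol}|_\Omega+\operatorname{area}|_\Sigma$. It is a $\Gamma$-invariant measure on $\mathbb H$, of mass $O(\delta)$ on the quotient. Put
$$\Phi_\ell(p)=\int_{B(p,\ell)}(\sinh|pq|)^{-h}\,dm(q).$$
On $\Omega$, the direction of $F(y)$ seen from $p$ has derivative at most $C/\sinh|p\,F(y)|$. Consider a random segment $\sigma$ from $p$, of length at most $\ell$, whose direction has density at most $\Lambda$. The coarea and area formulas give, for $f\ge0$,
$$\mathbb E\int_{\Omega\cap F^{-1}\sigma}f\le C\Lambda\int\frac{f(y)\,dy}{(\sinh|p\,F(y)|)^{h}},\qquad\mathbb E\,\Delta(\sigma)\le C\Lambda\,\Phi_\ell(p).\tag{5.1}$$
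Here $y$ ranges over the points of $\Omega$ mapped into the union of the possible segments.

We also need a potential which is localized in direction. It involves constants $L$ and $C_1$, to be fixed in Lemma 5.3 and in §5.4. Given a vector $\eta\ne0$ at $q$, with $|pq|\le L+1$, let $\varrho$ be the distance from $p$ to the complete geodesic tangent to $\eta$. Put
$$\kappa(p,\eta)=\mathbf 1_{\{\varrho\le C_1r\}}+|pq|^{-h}\,\mathbf 1_{\{\varrho\le C_1r|pq|\}},$$
and put $\kappa=0$ in all other cases. As a function of $p$, the first term is supported on a thin tube and the second on a thin double cone. So $\int\kappa(p,\eta)\,dp\le Cr^h$. Define
$$\Psi(p)=\int_\Omega\int\kappa(p,\eta_z(y))\,E(y,z)\,d\mu_y(z)\,dy .$$
By $\Gamma$-invariance, Fubini's theorem, (4.6) and (4.8),
$$\int_X\Phi_\ell\le C\ell\delta,\qquad\int_X\Psi\le Cr^h\delta .$$

Let $A$ be the set of points $x\in G$ such that $k(x)\le r$, the point $p=F(x)$ is not deeper than $T$ in a cusp, and
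$$\Phi_\ell(p)\le\ell\,r^{n+1}\quad\text{for }\ell\in\{r,\,L+1,\,T+5\},\qquad\Psi(p)\le r^{2n}.\tag{5.2}$$
The cusps beyond depth $T$ have volume $O(r^h)$. Hence Markov's inequality gives
$$\operatorname{Vol}(Y\smallsetminus A)+\operatorname{Vol}(X\smallsetminus F(A))\le Cr^2.\tag{5.3}$$

### 5.3. The measure of shadows

Fix $x\in A\cap U_W$ and $p=F(x)$. For a unit vector $v$ at $p$, let $\Pi(v,s)\subset\overline{\mathbb H}$ be the half-space $\{w:\langle\theta_w(p),v\rangle\ge\tanh s\}$. Its boundary is orthogonal to the ray in direction $v$, at distance $s$ from $p$. Put $S(v,s)=\pi^{-1}\Pi(v,s)$.

Suppose that $y\in U_W$ and that $F(y)$ lies in $\Pi(v,s)$, at distance at least 1 from its boundary. Then
$$\mu_y(S(v,s))\ge1/3.\tag{5.4}$$
Indeed, let $e$ be the unit vector at $F(y)$ pointing to that boundary. Outside $S(v,s)$ we have $\langle\eta_z,e\rangle\ge\tanh1>1/2$, whereas $\int\eta_z\,d\mu_y=0$.

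**Lemma 5.2.** *Uniformly in $x$ and $v$, and with constants independent of $L$, $C_1$ and $s$:*

*(i) $\mu_x(S(v,T))\ge c\,r^h$;*

*(ii) for fixed $s\ge1$, $\ \mu_x(S(v,s))+\mu_x(\pi^{-1}B(p,s))\le Ce^{-hs}+o(1)$ as $r\to0$.*

*Proof.* By (5.1) and (5.2), there is a generic segment $\sigma$ from $p$, with direction within $r$ of $v$ and length $T+a$ for some $a\in[4,5]$, such that $\Delta(\sigma)\le CTr^2$. We may assume that almost all its initial subsegments are generic.

(i) The endpoint of $\sigma$ lies in $\Pi(v,T)$. The hyperbolic sine of its distance to the boundary is at least
$$\sinh a-\tfrac{r^2}2\sinh(T+a)\cosh T>\sinh1.$$
The lift $\hat\sigma$ joins $x$ to a point $y$. It satisfies $\int_{\hat\sigma}k\le CTr$, so its length is at most $T+C$. By (4.8), $Z(y)\ge cZ(x)$. Hence $\mu_x\ge ce^{-hT}\mu_y$, and (5.4) applies.

(ii) Lift instead an initial subsegment of length between $s$ and $s+1$. The lift ends at some point $y$, has length at most $2s+3$, and satisfies $\int k=o(1)$. By (4.1) and (4.8), we have $Z(y)/Z(x)\to1$, and $|u_z(x)-u_z(y)|\le1$ off a set of $\mu_x$-measure $o(1)$.

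For $w\in\Pi(v,s)$, the function $\beta_w$ decreases along the ray in direction $v$ at rate at least $\tanh(s-\tau)$ at time $\tau\le s$. So $\beta_w(p)-\beta_w(F(y))\ge s-C$. Thus $b_z(x)-b_z(y)\ge s-C$ on a subset $S'\subset S(v,s)$ which omits only $\mu_x$-measure $o(1)$. Consequently
$$1\ge\mu_y(S')\ge ce^{hs}\mu_x(S').$$
Finally, $\mu_x(\pi^{-1}B(p,s))\le Ce^{2s}k(x)^2=o(1)$ by Lemma 4.3. ∎

**Lemma 5.3.** *One can choose $L\ge R$ so that, for small $r$, the following holds. If $x\in A\cap U_W$, $y\in U_{W'}$ and $d(x,y)\le R$, then $W'=W$ and $|F(x)F(y)|\le L$.*

*Proof.* Choose $s\ge R+1$ so that the bound in Lemma 5.2(ii) is less than $e^{-2hR}/3$ for small $r$, and put $L=s+1$. By (4.1), the sets $S(v,s)$ and $\pi^{-1}B(p,s)$ then have $\mu_y$-mass less than $1/3$.

If $W'\neq W$, Lemma 4.1(ii) gives a fibre of $\pi$ of $\mu_y$-mass greater than $1/2$. This is impossible, since every fibre lies in one of those sets. If $W'=W$ and $|p\,F(y)|>L$, we contradict (5.4). ∎

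### 5.4. The distance estimate

**Proposition 5.4.** *Let $x,y\in A\cap U_W$ have images $p,q$ with $0<D=|pq|\le L$. Let $a=D-d_X(p,q)\ge0$, where $d_X(p,q)$ is the distance between their projections to $X$. Then*
$$|d(x,y)-D|\le C(r^2+ra).$$

*Proof.* Let $v$ be the direction of $q$ at $p$, let $S=S(v,T)$, and let $\nu$ be the normalized restriction of $\mu_x$ to $S$. By Lemma 5.2(i) and (4.1),
$$\nu\le Cr^{-h}\mu_{x'}\quad\text{whenever }d(x,x')\le C.\tag{5.5}$$
Write $E_S(x')=\int_SE(x',z)\,d\mu_{x'}(z)$.

Call a unit vector $e$ at a point $p'$ *aligned* if it is within $O(r)$, in the unit tangent bundle, of a tangent vector of the oriented segment $[p,q]$. Then
$$1-\langle\eta_{\pi(z)}(p'),e\rangle\le Cr^2\qquad(z\in S).\tag{5.6}$$
To see this, put $w=\pi(z)$. By (4.7) we have $|\theta_w(p)-v|\le Cr$ and $1-|\theta_w(p)|^2\le Cr^2$. Isometries in a compact set act on the closed Klein ball by uniformly bi-Lipschitz maps, and they change $1-|\theta|^2$ by bounded factors. So the same bounds hold at $(p',e)$, which gives (5.6). In particular,
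$$\beta_{\pi(z)}(p)-\beta_{\pi(z)}(q)=D+O(r^2)\qquad(z\in S).\tag{5.7}$$

Along the lift $\hat\sigma$ of an arc with aligned tangent $e$, we have for $z\in S$
$$|du_z(\hat\sigma')|\le C(E+k+r^2),\qquad1-\langle\xi_z,\hat\sigma'\rangle\le C(E+k^2+r^2).\tag{5.8}$$
Off $G$ this is trivial. On $G$, both $O\hat\sigma'$ and $dF(\hat\sigma')$ are within $Ck$ of $e$. Also $1-\langle O\xi_z,e\rangle\le C(E+r^2)$, by (4.7) and (5.6). The first inequality follows because $du_z(\hat\sigma')=\langle\eta_z-O\xi_z,e\rangle+O(k)$, and the second follows from (4.7).

We now use two different paths. The first controls $u_z(x)-u_z(y)$, and the second is almost minimizing for $g$.

**Claim 1.** $\displaystyle\int|u_z(x)-u_z(y)|\,d\nu(z)\le C(r^2+ra)$.

Choose $p'$ uniformly in $B(p,r)$. Move it by the translations along the line $pq$, through translation length $D$. It traces an arc $\sigma_2$ with aligned tangent, which ends at a uniform point $q'$ of $B(q,r)$. Put $\sigma_1=[p,p']$ and $\sigma_3=[q',q]$. By (5.1) and (5.2),
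$$\mathbb E\,\Delta(\sigma_1)+\mathbb E\,\Delta(\sigma_3)\le Cr^{n+2}.\tag{5.9}$$

The arc $\sigma_2$ lies in the $r$-neighbourhood $\mathcal T$ of $[p,q]$. If two points of one $\Gamma$-orbit lie in $\mathcal T$, their nearest points on $[p,q]$ are at most $a+2r$ apart. Otherwise, jumping from one to the other would give a path in $X$ shorter than $d_X(p,q)$. Moreover $\mathcal T$ is not deeper than $T+L+1$ in a cusp, so each $r$-ball meeting it contains boundedly many points of any orbit. Hence every orbit meets $\mathcal T$ in at most $C(1+a/r)$ points, and
$$m(\mathcal T)\le C\delta(1+a/r).$$

The orbits of the translations are the fibres of a map to a hyperplane, with bounded derivative on $\mathcal T$. The fibre containing $\sigma_2$ is distributed with density $O(r^{-h})$. The coarea and area formulas therefore give
$$\mathbb E\,\Delta(\sigma_2)\le Cr^{-h}m(\mathcal T)\le Cr^4(1+a/r),\qquad\mathbb E\int_{\Omega\cap F^{-1}\sigma_2}E_S\le Cr^{-h}\Psi(p)\le Cr^{n+1}.\tag{5.10}$$
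For the second bound we used the first term of $\kappa$. By (5.6), for $z\in S$ the geodesic tangent to $\eta_z$ at a point of $\mathcal T$ passes within $C_1r$ of $p$, provided $C_1$ is large in terms of $L$.

By Markov's inequality, some generic choice satisfies all the bounds in (5.9) and (5.10), with a larger constant. Its lift has bounded length, and it ends at $y$, the only preimage of $q$.

Over $\sigma_1$ and $\sigma_3$, inequalities (4.8) and (5.5) give $\int|\nabla u_z|\,d\nu\le Cr^{-h/2}k$. By Lemma 5.1, these parts contribute at most
$$Cr^{-h/2}\,(r\cdot r^{n+2})^{1/2}=Cr^2 .$$
Over $\sigma_2$ we use (5.5), (5.8) and Lemma 5.1. This part contributes at most
$$C\big(r^{-h}r^{n+1}+r^2(1+a/r)^{1/2}+r^2\big)\le C(r^2+ra).$$
This proves Claim 1.

**Claim 2.** $\displaystyle0\le d(x,y)-\int\big(b_z(x)-b_z(y)\big)\,d\nu(z)\le Cr^2$.

The first inequality holds because $b_z$ is 1-Lipschitz. For the second, choose $p'$ uniformly in the ball of radius $rD$ about the midpoint of $[p,q]$, and let $\sigma=[p,p']\cup[p',q]$. Its tangents are aligned, and its directions at $p$ and at $q$ have density $O(r^{-h})$.

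For $z\in S$, the vector $\eta_z$ makes an angle $O(r)$ with $\sigma$, by (5.6). So the second term of $\kappa$ applies, at $p$ for the first segment and at $q$ for the second, again provided $C_1$ is large in terms of $L$. By (5.1), (5.2) and Markov's inequality, some generic $\sigma$ satisfies
$$\Delta(\sigma)\le Cr^2,\qquad\int_{\Omega\cap F^{-1}\sigma}E_S\le Cr^{-h}\big(\Psi(p)+\Psi(q)\big)\le Cr^{n+1}.$$
Its lift joins $x$ to $y$ and has bounded length. By (5.5) and (5.8),
$$\operatorname{len}\hat\sigma-\int\big(b_z(x)-b_z(y)\big)\,d\nu=\int_{\hat\sigma}\int\big(1-\langle\xi_z,\hat\sigma'\rangle\big)\,d\nu\,ds\le Cr^2 .$$
This proves Claim 2. The proposition follows from the two claims and (5.7). ∎

### 5.5. Proof of Theorem 1.2 a) and b)

Let $x,y\in A\subset Y$ be distinct, with images $p,q\in X$. If $d_X(p,q)\le R$, choose lifts of $p,q$ realizing this distance. Proposition 5.4 with $a=0$ gives
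$$d_Y(x,y)\le d_X(p,q)+Cr^2.$$
If $d_Y(x,y)\le R$, choose lifts of $x,y$ realizing this distance. Lemma 5.3 and Proposition 5.4 give, for small $r$,
$$d_Y(x,y)\ge d_X(p,q)+a-C(r^2+ra)\ge d_X(p,q)-Cr^2.$$
Thus $F|_A$ changes truncated distances by at most $Cr^2$. It is injective and $J\le1$, so by (5.3) the measure $(\mathrm{id},F)_*(J\operatorname{vol}|_A)$ shows that
$$\square_R(g,X)\le Cr^2=C\delta^{2/(n+3)}.$$

If $\operatorname{Ent}(Y,g)=h$, apply this to $(1+\delta)^2g$, which changes volumes and truncated distances by $O(\delta)$. Values of $\delta\le1$ which are not small are covered by enlarging $C$. This proves b).

The inequality in a) is (4.5), and the value of MinEnt for full $X$ follows from Proposition 3.1. If $X\neq\emptyset$ and equality holds, rescale $g$ so that its entropy is $h$. Then b) gives $\square_R(g,X)=0$. So $(Y,g)$ is locally isometric to $X$, and $g$ is hyperbolic. ∎

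## 6. Bounding the Gromov–Prokhorov distance from below

Let $X$ be full and non-empty, and let $\Gamma\backslash\mathbb H$ be one of its components. Fix $o\in\mathbb H$ and a small $\rho<R/100$ such that $B(o,100\rho)$ embeds in $X\smallsetminus P$. Fix also $c_0>0$ much smaller than $\rho$. For small $r>0$ put
$$\alpha=r^{2/h}\ge r,\qquad\ell=c_0(r/\alpha)^2\le c_0 .$$
Let $I$ be a segment of length $\ell$ centred at $o$. Define a distance $d_*$ on $\mathbb H$ by minimizing over polygonal paths, where a side contained in $\Gamma I$ costs $1-\alpha^2$ times its length. Travelling along the whole of $I$ saves $\alpha^2\ell=c_0r^2$.

### 6.1. Entropy and the Poincaré series

We use exponential mixing of the geodesic flow $\phi_t$ on $\Gamma\backslash\mathbb H$ ([Mo], see also [KM]). For the normalized Liouville measure, some Sobolev norm $\|\cdot\|$, all smooth compactly supported $f,f'$ and all $t\ge0$,
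$$\Big|\int f\cdot(f'\circ\phi_t)-\int f\int f'\Big|\le Ce^{-ct}\|f\|\,\|f'\|.\tag{6.1}$$

**Lemma 6.1.** *The series $\sum_{\gamma\in\Gamma}e^{-s\,d_*(o,\gamma o)}$ converges for $s=h+Cr^{n+3}$.*

*Proof. Step 1: only well aligned shortcuts help.* Call $\gamma'\notin\{1,\gamma\}$ *useful* for $\gamma$ if $[o,\gamma o]$ passes within $Cr$ of $\gamma'o$, in a direction within $C\alpha$ of a direction of $\gamma'I$. If there are $N_\gamma$ useful elements, we claim that
$$d_*(o,\gamma o)\ge|o\,\gamma o|-r^2(N_\gamma+2).\tag{6.2}$$

Consider a polygonal path from $o$ to $\gamma o$. Straightening it between its first and last visits to a translate of $I$ does not increase its cost. So we may assume that it has at most one side in each translate. Let $\tau$ be the position of the nearest point on $[o,\gamma o]$. The hyperbolic length of the path is $|o\,\gamma o|+\int(1-\tau')$, and the integrand is non-negative.

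For each side in a translate $\gamma'I$ with $\gamma'\ne1,\gamma$, take a subpath of length $\rho$ containing it. These subpaths are disjoint. Suppose that $\int(1-\tau')$ over one of them is less than the saving on that side, which is at most $r^2$. Then the subpath comes close to $[o,\gamma o]$, away from its ends.

Let $\varrho$ be the distance to $[o,\gamma o]$, and let $\vartheta$ be the angle between the path and $\nabla\tau$. In Fermi coordinates,
$$1-\tau'=1-\frac{\cos\vartheta}{\cosh\varrho}\ge c\big(\vartheta^2+\min\{\varrho,1\}^2\big),\qquad|\varrho'|\le\vartheta .$$
Hence $\varrho\le Cr$ on the subpath, and $\vartheta\le C\alpha$ somewhere on the side. Since $\ell\alpha\le r$, the element $\gamma'$ is useful. This proves (6.2).

*Step 2: expansion of the series.* Let $\mathcal N$ be a maximal $r$-separated set of unit vectors at $o$ lying within $C\alpha$ of the two directions of $I$. Then $\#\mathcal N\le C(\alpha/r)^h$. For $v,w\in\mathcal N$, let $\Gamma(v,w)$ be the set of $\gamma\ne1$ such that $[o,\gamma o]$ has initial vector within $Cr$ of $v$ and final vector within $Cr$ of $\gamma w$.

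For $h<s\le h+1$ we have $e^{sr^2N_\gamma}\le(1+Cr^2)^{N_\gamma}$. Expand this as a sum over the subsets $\{\gamma_1,\dots,\gamma_j\}$ of useful elements, ordered along $[o,\gamma o]$. Label $\gamma_i$ by a vector $v_i\in\mathcal N$ such that $\gamma_iv_i$ is within $Cr$ of the tangent of $[o,\gamma o]$. Then $\gamma_i^{-1}\gamma_{i+1}\in\Gamma(v_i,v_{i+1})$. Also, the polygon through $o,\gamma_1o,\dots,\gamma_jo,\gamma o$ has length at most $|o\,\gamma o|+Cjr$.

Let $\mathcal P_s<\infty$ be the hyperbolic Poincaré series. It follows that
$$\sum_\gamma e^{-s\,d_*(o,\gamma o)}\le C\mathcal P_s+C\,\#\mathcal N\,\mathcal P_s^2\sum_{j\ge1}(Cr^2)^j\,\Theta^{j-1},\qquad\Theta=\max_v\sum_w\sum_{\gamma\in\Gamma(v,w)}e^{-s|o\,\gamma o|}.\tag{6.3}$$

*Step 3: estimate of $\Theta$.* Let $V_v$ be the $Cr$-neighbourhood of $\{\phi_\tau v:|\tau|\le3\}$ in the unit tangent bundle of $\mathbb H$. It has volume $O(r^{2h})$.

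Suppose that $\gamma\in\Gamma(v,w)$ and $t\le|o\,\gamma o|<t+1$, with $t$ large. Consider the unit vectors based within distance 1 of $o$ whose geodesics meet $B(o,r)$ and then $B(\gamma o,r)$. They form a subset of $V_v\cap\phi_{-t}(\gamma V_w)$ of measure at least $cr^{2h}e^{-ht}$.

Sum over $\gamma$, and apply (6.1) to the periodizations of smooth majorants of $\mathbf 1_{V_v}$ and $\mathbf 1_{V_w}$. These can be chosen with integrals $O(r^{2h})$ and norms $O(r^{-C})$. The number of such $\gamma$ is therefore at most
$$Cr^{-2h}e^{ht}\big(r^{4h}+r^{-C}e^{-ct}\big).$$
This is at most $Cr^{2h}e^{ht}$ for $t\ge t_0=C\log(1/r)$.

For $t<t_0$ we use the bound $Ce^{ht}$ on the total number of orbit points at that distance, noting that each $\gamma$ lies in boundedly many of the sets $\Gamma(v,w)$. Altogether,
$$\Theta\le C\log(1/r)+\frac{C(\alpha/r)^hr^{2h}}{s-h}=C\log(1/r)+\frac{Cr^{n+1}}{s-h}.$$
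So the geometric series in (6.3) converges when $r$ is small and $s-h$ is a sufficiently large multiple of $r^{n+3}$. ∎

### 6.2. The metrics

Multiply hyperbolic lengths in $X$ by a smooth function with values in $[1-\alpha^2,1]$, equal to $1-\alpha^2$ on $I$ and to 1 outside the $\omega$-neighbourhood of $I$. The resulting metric $g'$ has volume at most $\operatorname{Vol}(X)$, and its lifted distance satisfies
$$d'\le d_*\le d'+C\omega(1+d').$$
For the second inequality, consider a minimizing path. In each translate of the neighbourhood, replace the part between first entry and last exit by a subsegment of the translate of $I$ and two connecting segments. Each replacement costs at most $4\omega$, and there are $O(1+d')$ of them.

Choose $\omega$ very small in terms of $r$. Apply Lemma 6.1 and Proposition 3.1, and rescale by a factor $1+O(r^{n+3})$. We obtain a $Cr^{n+3}$-minimal metric $g$ on $Y$, together with a copy of $B(o,30\rho)$ in $Y$. On this copy, $d_Y$ differs from $d_*$ by $o(r^2)$, and the volume measure differs from the hyperbolic one by $o(r^2)$ in total variation.

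### 6.3. Proof of Theorem 1.2 c)

It suffices to show that $\square_R(g,X)\ge cr^2$. Suppose instead that $\square_R(g,X)<\epsilon=c_2r^2$, where $c_2$ is a sufficiently small constant, and take a measure as in the definition. Say that $y\in Y$ has a *partner* $\bar y\in X$ if $(y,\bar y)$ lies in its support. The points without a partner have volume at most $\epsilon$.

*Choosing $n+2$ points.* For a small constant $c_1$, consider the points at distance between $\rho$ and $2\rho$ from $o$ whose direction is within $c_1\alpha$ of a direction of $I$. This set has volume at least $c\alpha^h=cr^2$, and it is invariant under the geodesic symmetry at $o$. So it contains two symmetric points $p,q$ which both have partners.

Passing through $I$ lengthens $[p,q]$ by at most $Cc_1^2\alpha^2\ell$ and saves $\alpha^2\ell$. Hence
$$c_0r^2/2\le|pq|-d_*(p,q)\le c_0r^2 .$$

In the hyperplane through $o$ orthogonal to $I$, fix a non-degenerate $(n-1)$-simplex of diameter $\rho/10$ at distance $\rho$ from $o$. Choose points $z_1,\dots,z_n$ having partners, in small fixed balls about its vertices. The segments $[z_i,z_j]$, $[p,z_i]$ and $[q,z_i]$ stay a definite distance away from $I$. So, for small $r$, $d_*$ equals the hyperbolic distance on these pairs.

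*These points do not fit in $\mathbb H$.* Any $n+2$ points $x_i\in\mathbb H$ satisfy
$$\det(\cosh|x_ix_j|)=0,\tag{6.4}$$
because they are linearly dependent in the hyperboloid model. For our points, the cofactor of the $(p,q)$ entry is
$$\pm\det(p,z_1,\dots,z_n)\det(q,z_1,\dots,z_n),$$
which is bounded away from zero. So the determinant formed with $d_*$ has absolute value at least $cr^2$. If $c_2$ is small, the determinant formed with the $d_X$-distances between the partners is non-zero as well.

*The partners do fit in $\mathbb H$.* Take a point $o'$ within $\rho/10$ of $o$ having a partner $\bar o$. The partners of the points of $B_Y(o',20\rho)$ lie in $B_X(\bar o,20\rho+\epsilon)$. As $r\to0$, the volume of the latter ball is therefore at least that of a hyperbolic $20\rho$-ball, minus $o(1)$.

It follows that $B_X(\bar o,19\rho)$ is an embedded hyperbolic ball for small $r$. Otherwise a lift of the larger ball would overlap one of its translates in a definite volume. All $n+2$ partners lie within $3\rho$ of $\bar o$, so they lift isometrically to $\mathbb H$ and satisfy (6.4). This is a contradiction.

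Given a small $\delta$, choose $r$ with $Cr^{n+3}=\delta$. The metric $g$ is then $\delta$-minimal, and $\square_R(g,X)\ge c\,\delta^{2/(n+3)}$. ∎
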